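\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\sr}{sr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\dv}{div}
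\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{K-stability and GIT for intersections of\\ quadrics and cubics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Tian proposed to reduce the K\"ahler--Einstein problem to a single projective
embedding. We study such a reduction for complete intersections of large
dimension. Every K-semistable limit of intersections of $a$ quadrics and $b$
cubics of dimension at least $230(a+2b)^2$ is shown to be again such an
intersection. It follows that for intersections of any fixed number of
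hypersurfaces of degree $d$, in large dimension, K-stability coincides with
classical GIT stability precisely when $d\le3$. In particular, this decides
which intersections of cubics of large dimension, with arbitrary singularities,
are K\"ahler--Einstein. The proof uses quantized log canonical thresholds and
needs no a priori bound on the singularities of the limit.
\end{abstract}

\tableofcontents

\section{Introduction}

This article asks how much of the K\"ahler--Einstein problem on a Fano variety
can be seen in one projective embedding. We consider complete intersections,
where there is an obvious candidate for that embedding. The main difficulty is
that the embedding need not survive when K\"ahler--Einstein manifolds
degenerate. We show that it does survive if the equations have degree at most
three and the dimension is large.

\subsection{Stabilization of the K\"ahler--Einstein problem}

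Tian showed that the K\"ahler potentials of a polarized manifold are
approximated by the finite-dimensional spaces $\cH_k$ of Fubini--Study
potentials of level $k$ \cite{Tian90}. He then asked whether, on a Fano
manifold, the invariant $\alpha_G$ can be computed on a single $\cH_k$, that
is, whether $\alpha_{k,G}=\alpha_G$ for large $k$ \cite[Question 1]{Tian90}.
Jin--Rubinstein proved that for toric Fano manifolds the first level already
suffices \cite{JR}. For other polarizations, Jin found a counterexample
\cite{Jin}.

The purpose of Tian's question is a finite-dimensional test for the existence
of K\"ahler--Einstein metrics. However, $\alpha_G$ gives only a sufficient
condition. The necessary and sufficient condition is K-polystability
\cite{Tian97}, for singular Fano varieties as well \cite{Berman,LXZ}, and it
involves all levels at once. So the sharp form of Tian's question is whether a
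given embedding detects K-polystability. This is the form we study; we do not
address the invariants $\alpha_{k,G}$ themselves.

Let
$$
\Gr:=\Gr\big(c,\CC[x_0,\ldots,x_N]_d\big),\qquad N=n+c,
$$
and for $W\in\Gr$ let $X_W\subset\PP^N$ be the scheme defined by the forms in
$W$. The finite-dimensional test for $X_W$ is the stability of $W$ in the sense
of geometric invariant theory (GIT), for the action of $\SL(N+1)$ and the
Pl\"ucker polarization.

\begin{problem}\label{GITProb}
For which $c,d,n$ is $X_W$ an $n$-dimensional K\"ahler--Einstein Fano variety
exactly when $W$ is GIT polystable?
\end{problem}

\subsection{Limits of complete intersections}

Since the work of Mabuchi--Mukai \cite{MM} and Odaka--Spotti--Sun \cite{OSS},
it has been understood that the heart of Problem \ref{GITProb} is a compactness
question. It makes sense for any multidegree (limits are defined in
\S\ref{LimitSubSec}).

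\begin{problem}\label{LimitProb}
Is every K-semistable limit of smooth Fano complete intersections a complete
intersection of the same multidegree?
\end{problem}

By Donaldson--Sun \cite{DS} and Berman \cite{Berman}, these limits include all
Gromov--Hausdorff limits of K\"ahler--Einstein complete intersections. The
theorem of Donaldson--Sun embeds them at some level $k$, which is not explicit.
Problem \ref{LimitProb} asks whether the hyperplane class itself will do.

\subsection{Results}

Our first result resolves Problem \ref{LimitProb} for any number of equations
of degree at most three, once the dimension is large.

\begin{theorem}\label{MainThm}
Let $a,b\ge0$ be integers with $\kappa:=a+2b\ge1$, and let $n\ge230\kappa^2$.
Every K-semistable limit of smooth $n$-dimensional complete intersections of
$a$ quadrics and $b$ cubics is a complete intersection of $a$ quadrics and $b$
cubics in $\PP^{n+a+b}$.
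\end{theorem}

This leads to a complete answer to Problem \ref{GITProb} in large dimension.
(We leave out the trivial case of a single quadric.)

\begin{theorem}\label{GITThm}
Let $c\ge1$ and $d\ge2$ with $(c,d)\ne(1,2)$, and let $n\ge230c^2(d-1)^2$. The
following are equivalent.
\begin{enumerate}[(i)]
\item $d\le3$.
\item Every K-semistable limit of smooth $n$-dimensional complete intersections
of $c$ hypersurfaces of degree $d$ is a complete intersection of the same type.
\item For every $W\in\Gr$, the scheme $X_W$ is an $n$-dimensional K-semistable
Fano variety if and only if $W$ is GIT semistable.
\end{enumerate}
When these hold, $X_W$ is an $n$-dimensional K\"ahler--Einstein Fano variety if
and only if $W$ is GIT polystable, and the quotient $\Gr/\!/\SL(N+1)$ is a
connected component of the K-moduli space.
\end{theorem}

No assumption is made on the singularities of $X_W$. For instance, part of the
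statement is that a GIT semistable pencil of cubics in sufficiently many
variables defines a normal variety with klt singularities.

The proof of Theorem \ref{MainThm} has three main ingredients. Let $R$ be the
section ring of a K-semistable limit. The first is that any $19\kappa$ linearly
independent elements of $R_1$ form a regular sequence (Proposition
\ref{RegularProp}). This forces the relations of $R$ in degrees two and three
to have large slice rank. Consequently, the sections of degree at most two
define a second limit of the same family, which is a weighted complete
intersection (Proposition \ref{ModelProp}). The second ingredient is an
estimate for the quantized stability thresholds of this second limit: along
subvarieties of small codimension they are asymptotically at least as large as
those of $\PP^n$ (Proposition \ref{LocalProp}). The third is an inequality that
compares two limits (Lemma \ref{CompareLem}). Used in both directions, it shows
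that the two limits coincide. Used once more, it rules out generators of degree
two.

We have not tried to optimize the constant $230$, and we do not know whether
the bound on $n$ has to be quadratic. When both $a$ and $b$ are positive,
Theorem \ref{MainThm} describes the limits, but we do not give a numerical test
for their stability.

\bigskip
\noindent
{\bf Relation to earlier works.}
Problem \ref{GITProb} has a positive answer for intersections of two quadrics
in every dimension, by Spotti--Sun \cite{SS} (see \cite{MM,OSS} for surfaces).
For cubic hypersurfaces it was solved in dimensions two, three and four in
\cite{OSS,LX,Liu}. Spotti--Sun reduced the general case to the ordinary double
point gap conjecture \cite[Theorem 1.3]{SS}, a proof of which appeared recently
\cite{OAI}. K.~Liu and H.~Xu also prove that K-polystable limits of smooth
cubic hypersurfaces of dimension at least six are cubics \cite[\S2]{LiuXu}.
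Quartic threefolds are known to have limits that are not hypersurfaces
\cite{ACKLP}. For arbitrary multidegree, Campo--DeVleming--Duarte Guerreiro
show that the general Fano complete intersection is K-polystable \cite{CDG}.
We are not aware of an earlier determination, in large dimension, of the limits
of complete intersections of codimension at least two that involve a cubic.

The approach of \cite{SS,LX,Liu} bounds the singularities of the limit from
below by the ratio of its volume to that of $\PP^n$. In our setting this ratio
tends to $(2/e)^a(3/e^2)^b$, which is already less than $1/6$ for two cubics
and decays exponentially with the codimension. We do not use it.

Several of our tools are borrowed. Lemma \ref{JetLem} is an application of the
jet inequality of Lyu--Zhang \cite{LZ}. The principle that forms of large rank
behave like independent variables is that of Ananyan--Hochster \cite{AH}, and
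the tangent space argument in Lemma \ref{HessLem} is close to one of
Cohen--Moshkovitz \cite{CM}. The sections used in \S\ref{LocalSec} are a
weighted version of Pukhlikov's hypertangent divisors \cite{Puk}; compare the
monomial count in \cite[\S2]{LiuXu}. Testing each of two limits with the
divisor given by the other is an idea of Blum--Xu \cite{BX}. The passage from
Theorem \ref{MainThm} to GIT is a variant of the moduli continuity method of
\cite{MM,OSS,SS}.

\bigskip
\noindent
{\bf Organization.}
Section \ref{SetupSec} fixes notation and collects what we need about
K-semistability and slice rank. Linear forms on the limit are studied in
\S\ref{LinearSec}. The weighted complete intersection is constructed in
\S\ref{ModelSec} and its thresholds are estimated in \S\ref{LocalSec}.
Theorem \ref{MainThm} is proved in \S\ref{CompareSec} and Theorem \ref{GITThm}
in \S\ref{GITSec}. Section \ref{ExamplesSec} contains examples.

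\section{Algebraic set-up}\label{SetupSec}

We work over $\CC$. A Fano variety is a projective variety with klt
singularities and ample anticanonical class. Our reference for K-stability is
\cite{Xu}. Until the end of \S\ref{CompareSec} we fix $a,b,\kappa,n$ as in
Theorem \ref{MainThm} and set
\begin{equation}\label{NumbersEq}
c:=a+b,\qquad N:=n+c,\qquad r:=n+1-\kappa\ge229\kappa^2.
\end{equation}
Thus $r$ is the index of the complete intersections.

\subsection{Limits and their section rings}\label{LimitSubSec}

Let $O$ be the local ring of a smooth curve at a closed point, with uniformizer
$t$ and fraction field $K$. A \emph{K-semistable limit} of smooth complete
intersections is a K-semistable Fano variety $Y$ that is the special fiber of a
flat projective family $\cY\to\Spec O$, where $\cY$ is normal, $-K_{\cY}$ is
$\QQ$-Cartier and ample, and the generic fiber is a smooth complete
intersection in $\PP^N_K$. We fix such a family, whose generic fiber is cut out
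by $a$ quadrics and $b$ cubics.

Let $H_\cY$ be the closure of a hyperplane section of the generic fiber. Since
$Y$ is a principal prime divisor, $-K_\cY\sim rH_\cY$. By inversion of
adjunction $\cY$ is klt, so the sheaves $\cO_\cY(mH_\cY)$ are Cohen--Macaulay
\cite[Corollary 5.25]{KM}. Hence they restrict to $\cO_Y(mH)$, where $H$ is an
ample $\QQ$-Cartier Weil divisor with $-K_Y\sim rH$. By Kawamata--Viehweg
vanishing, $H^1(Y,mH)=0$ for $m\ge0$. Therefore the finitely generated algebra
$$
\cR:=\bigoplus_{m\ge0}H^0(\cY,mH_\cY)
\qquad\text{satisfies}\qquad
\cR/t\cR=R:=\bigoplus_{m\ge0}H^0(Y,mH).
$$
In particular, the numbers $M_m:=\dim R_m$ are given by
\begin{equation}\label{HilbertEq}
\sum_{m\ge0}M_m\tau^m=\frac{(1-\tau^2)^a(1-\tau^3)^b}{(1-\tau)^{N+1}},
\end{equation}
and
\begin{equation}\label{SumEq}
\sum_{j<m}M_j=(1+o(1))\frac{mM_m}{n+1}.
\end{equation}
Note that $H$ is not assumed to be Cartier.

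\subsection{Two consequences of K-semistability}

By a \emph{basis product} of level $m$ in a graded ring we mean the product of
the elements of a basis of its part of degree $m$. In estimates that use
K-semistability, $m$ tends to infinity through the multiples of a fixed
sufficiently divisible integer.

\begin{lemma}\label{DeltaLem}
The cone $\Spec R$ is klt, and in particular Cohen--Macaulay. Every basis
product $\sigma\in R$ of level $m$ satisfies
$$
\lct(\Spec R;\sigma)\ge\frac{r-o(1)}{mM_m},
$$
where the error term does not depend on the basis.
\end{lemma}

\begin{proof}
The cone over a Fano variety is klt, and for $0\ne\sigma\in R_k$ with divisor
$D$ on $Y$,
$$
\lct(\Spec R;\sigma)=\min\{\lct(Y;D),\,r/k\}.
$$
For a Cartier polarization this is \cite[Lemma 3.1]{Kol}. In general, pass to a
Veronese subring; the resulting map of cones is finite and \'etale in
codimension one, so \cite[Proposition 5.20]{KM} applies. For a basis product,
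$k=mM_m$ and $(r/k)D$ is an anticanonical divisor of basis type in the sense of
Fujita--Odaka \cite{FO}. The infimum of the thresholds of such divisors
converges to $\delta(Y)$, and $\delta(Y)\ge1$ because $Y$ is K-semistable
\cite[Theorems A and B]{BJ}.
\end{proof}

\begin{lemma}\label{JetLem}
The subring of $R$ generated by $R_1$ has dimension at least $n+1-b$.
Equivalently, the closure of the image of $\Spec R\to R_1^*=\CC^{N+1}$ has
codimension at most $\kappa$.
\end{lemma}

\begin{proof}
We follow \cite[\S2]{LZ}. The tangent sheaf of a K-semistable Fano variety is
slope semistable \cite[Theorem 6 and Remark 4]{DGP}. By \cite{Fl}, there is a
general complete intersection curve $\Gamma\subset Y_{\rm reg}$ on which
$\Omega_Y$ is semistable. Then $\Sym^j\Omega_Y\otimes\cO(H)|_\Gamma$ is
semistable of slope $(1-jr/n)H\cdot\Gamma$. Filter the trivial bundle
$R_1\otimes\cO_\Gamma$ by the kernels of the jet maps of $Y$. The $j$-th graded
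piece is a subsheaf of $\Sym^j\Omega_Y\otimes\cO(H)|_\Gamma$; call its rank
$\rho_j$. Adding degrees gives
$$
\sum_jj\rho_j\le\frac{n(N+1)}r=n+\kappa+c+\frac{(\kappa+c)(\kappa-1)}{r}
<n+\kappa+c+1 .
$$
Here $\rho_0=1$, and $\rho_1$ is the dimension of the image of $Y$ under $|H|$.
The left side is at least $\rho_1+2(N-\rho_1)$. Hence
$n-\rho_1\le\kappa-c=b$.
\end{proof}

\subsection{Slice rank}

The \emph{slice rank} $\sr(G)$ of a form $G$ is the least codimension of a
linear subspace on which $G$ vanishes. Equivalently, it is the least number of
linear forms that generate an ideal containing $G$. Restriction to a subspace
of codimension $k$ lowers the slice rank by at most $k$, and does not raise it.
The slice rank of a quadric is at least half of its rank.

\begin{lemma}\label{HessLem}
Let $\cP$ be a $q$-dimensional space of polynomials on a vector space $V$.
Suppose that every nonzero $\Phi\in\cP$ has degree two or three, and that its
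top degree form has slice rank greater than $\rho$. Let $Z\subset V$ be an
irreducible subvariety, and let $x$ be a general point of $Z$.
\begin{enumerate}[(i)]
\item If $\codim Z+q-1\le\rho$, then $d\Phi(x)\ne0$ for all nonzero
$\Phi\in\cP$.
\item If $\codim Z+q-1+k\le\rho$, then $\Hess\Phi(x)$ has rank greater than $k$
for all nonzero $\Phi\in\cP$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose one of the conclusions fails. The pairs $(x,[\Phi])$ that violate it
form a closed subset of $Z\times\PP(\cP)$ that dominates $Z$. Projecting to
$\PP(\cP)$, we find a single $\Phi\ne0$ that violates it along an irreducible
subvariety $Z'$ of codimension at most $\codim Z+q-1$.

We claim that the top degree form of $\Phi$ vanishes on
$T_xZ'\cap\ker\Hess\Phi(x)$ for general $x\in Z'$. This is clear in degree two.
In degree three, the kernels form a vector bundle near $x$ on $Z'$. Let $u$ be
a local section. Differentiating $\Hess\Phi(u,u)=0$ in a direction $v\in T_xZ'$
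gives $D^3\Phi(v,u,u)=0$. If $u(x)\in T_xZ'$ we may take $v=u(x)$, and the
claim follows.

In case (ii) this subspace has codimension at most $\codim Z'+k\le\rho$. In
case (i), $d\Phi$ vanishes on $Z'$, so $T_xZ'\subset\ker\Hess\Phi(x)$ and the
codimension is $\codim Z'\le\rho$. Both contradict the hypothesis.
\end{proof}

\begin{definition}\label{SystemDef}
Give the variables $x_i$ degree one, and let $z_1,\ldots,z_s$, $s\ge0$, be
variables of degree two. A \emph{system} is a finite list of quadrics $Q_i(x)$
and of polynomials
$$
F_j=G_j(x)+\sum_{i=1}^s\ell_{ji}(x)z_i,
$$
where the $G_j$ are cubic forms and the $\ell_{ji}$ are linear forms. Its
\emph{slice rank} is the least slice rank of a nontrivial linear combination of
the $Q_i$, or of the $G_j$. We write $\Sigma$ for the set of points $(x,z)$ at
which the differentials $d_xQ_i,d_xF_j$, taken in the variables $x$ only, are
linearly dependent.
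\end{definition}

\begin{lemma}\label{NormalLem}
If a system with $q$ members has slice rank greater than $\rho$, then
$\codim\Sigma>\rho-q+1$. If its slice rank is greater than $2q$, it is a
regular sequence and $\CC[x,z]/(Q,F)$ is a normal domain.
\end{lemma}

\begin{proof}
For the first statement, fix $z$ and apply Lemma \ref{HessLem} (i) to the span
of the $Q_i$ and the $F_j(\,\cdot\,,z)$. Taking $\rho=2q$ gives
$\codim\Sigma\ge q+2$. Every component of the zero scheme has codimension at
most $q$, and off $\Sigma$ this scheme is smooth of codimension $q$. So it is a
complete intersection that is regular in codimension one, hence normal. It is
connected because it is a cone.
\end{proof}

\section{Linear forms on a K-semistable limit}\label{LinearSec}

\subsection{Average exponents}

Let $\Lambda$ be the localization of $R$ at a prime ideal. Let $g_1,\ldots,g_p$
be a regular sequence in its maximal ideal, let $I$ be the ideal they generate,
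and let $w\in\ZZ_{>0}^p$. We need only two cases: either $w=(1,\ldots,1)$, or
$\Lambda$ is regular and $I$ is its maximal ideal. In both, the filtration by
the ideals $(g^\alpha:w\cdot\alpha\ge\lambda)$ has graded ring
$(\Lambda/I)[X_1,\ldots,X_p]$. Order $\NN^p$ first by $w\cdot\alpha$ and then
lexicographically. For $0\ne f\in\Lambda$, let $\nu(f)$ be the least exponent
that occurs in the initial form of $f$.

The function $\nu$ filters $R_m$. Let $M_m(\alpha)$ be the dimension of the
graded piece of index $\alpha$. For $\phi:\NN^p\to[0,\infty)$, set
$$
T_m(\phi):=\sum_\alpha M_m(\alpha)\phi(\alpha),\qquad
E_m(\phi):=\frac{n+1}{mM_m}\,T_m(\phi).
$$
Suppose that $\ell\in R_1$ has initial form $X^\beta$. Then
$\nu(\ell f)=\nu(f)+\beta$, so
\begin{equation}\label{ShiftEq}
M_m(\alpha+\beta)\ge M_{m-1}(\alpha).
\end{equation}

\begin{lemma}\label{AverageLem}
If some $\ell\in R_1$ has initial form $X^\beta$, and
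$\phi(\alpha+\beta)\ge\phi(\alpha)+1$ for all $\alpha$, then
$E_m(\phi)\ge1-o(1)$.
\end{lemma}

\begin{proof}
By \eqref{ShiftEq}, $T_m(\phi)\ge T_{m-1}(\phi)+M_{m-1}$ for all $m\ge1$. Now
use \eqref{SumEq}.
\end{proof}

\subsection{Regular sequences}

Lemma \ref{AverageLem} bounds average exponents from below, and Lemma
\ref{DeltaLem} bounds them from above. The two bounds differ only by the factor
$(n+1)/r$. The next result exploits this.

\begin{proposition}\label{RegularProp}
Any $k\le19\kappa$ linearly independent elements of $R_1$ form a regular
sequence in $R$.
\end{proposition}

\begin{proof}
As $R$ is Cohen--Macaulay, we must show that they generate an ideal of height
$k$. This is clear for $k=1$. Take a counterexample $\ell_1,\ldots,\ell_k$ with
$k$ minimal, let $U$ be its span, and set $p:=k-1$. Then $U$ lies in a prime
$\fp$ of height $p$. By minimality, any $p$ independent elements of $U$ form a
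system of parameters of the local ring $(\Lambda,\fm):=(R_\fp,\fp R_\fp)$.

\medskip
\noindent{\it Step 1: any $p$ independent elements of $U$ generate $\fm$.}
Let $I$ be the ideal they generate, and take $w=(1,\ldots,1)$. Lemma
\ref{AverageLem} gives $E_m(|\alpha|)\ge p-o(1)$. The product of a basis
adapted to $\nu$ lies in $I^{T_m(|\alpha|)}$. So Lemma \ref{DeltaLem} and
\eqref{NumbersEq} give
$$
\lct(\fm)\ge\lct(I)\ge\frac{rp}{n+1}=p-\frac{p\kappa}{n+1}>p-\frac12 .
$$
In particular, the multiplier ideal $\cJ(\fm^{p-1})$ is trivial. Let $J$ be a
reduction of $\fm$ generated by $p$ elements. Skoda's theorem, which is valid on
klt varieties \cite[\S9.6]{Laz}, gives
$$
\fm=\fm\,\cJ(\fm^{p-1})\subset\cJ(\fm^p)=J\,\cJ(\fm^{p-1})=J .
$$
Thus $\Lambda$ is regular. If $I\ne\fm$, then
$I\subset(u_1,\ldots,u_{p-1},u_p^2)$ for some regular parameters $u_i$, and
hence $\lct(I)\le p-\frac12$. So $I=\fm$.

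\medskip
\noindent{\it Step 2: a linear form with a quadratic initial term.}
Write $\ell_k=\sum_{i\le p}\psi_i\ell_i$ with $\psi_i\in\Lambda$, and let $Z$
be the zero set of $\fp$. If every $\psi_i|_Z$ were constant, some nonzero
element of $U$ would lie in $\fm^2$, contrary to Step 1. So we may assume that
$\psi_1|_Z$ is not constant. Let $\gamma\in\CC$ be general, and localize $R$ at
the generic point of a component of $Z\cap\{\psi_1=\gamma\}$. This local ring
is regular, with regular parameters
$$
\ell_1,\ \ldots,\ \ell_p,\ u:=\psi_1-\gamma .
$$
Give $\ell_1$ and $u$ weight one, and $\ell_2,\ldots,\ell_p$ weight three. The
linear form
$$
\ell_k-\gamma\ell_1=u\ell_1+\sum_{2\le i\le p}\psi_i\ell_i
$$
has initial form $X_1X_k$, where $X_k$ corresponds to $u$.

\medskip
\noindent{\it Step 3: the exponents $\alpha_1$ and $\alpha_k$ are too close.}
By Lemma \ref{AverageLem},
$$
E_m(\min\{\alpha_1,\alpha_k\})\ge1-o(1),\qquad
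E_m(\alpha_i)\ge1-o(1)\quad(2\le i\le p).
$$
The monomial valuation with our weights has log discrepancy $3p-1$. Applying
Lemma \ref{DeltaLem} to an adapted basis, we get
$$
E_m(w\cdot\alpha)\le(3p-1)(1+\kappa/r)+o(1).
$$
Subtracting the lower bounds,
\begin{equation}\label{CloseEq}
E_m(|\alpha_1-\alpha_k|)\le\epsilon+o(1),\qquad
\epsilon:=\frac{(3p-1)\kappa}{r}<\frac{57}{229}<\frac14 .
\end{equation}
On the other hand, apply \eqref{ShiftEq} $j$ times with $\ell=\ell_1$. This
gives
$$
T_m(|\alpha_1-\alpha_k|)\ge jM_{m-j}-T_{m-j}(|\alpha_1-\alpha_k|).
$$
Take $m=(n+1)j$ with $j$ large and sufficiently divisible. Then \eqref{CloseEq}
holds at both levels $m$ and $m-j$, and $M_{m-j}/M_m\to(n/(n+1))^n>1/3$.
Dividing by $jM_m$ we obtain $\epsilon\ge(1-\epsilon)/3$, which contradicts
$\epsilon<1/4$.
\end{proof}

\section{A weighted complete intersection model}\label{ModelSec}

Let $x_0,\ldots,x_N$ be a basis of $R_1$. Let $z_1,\ldots,z_s$ be a basis of a
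complement in $R_2$ to the image of $\Sym^2R_1$. Lift these elements to $\cR$,
let $\cA\subset\cR$ be the $O$-algebra generated by the lifts, and set
$$
A:=\cA/t\cA .
$$
The generic fiber is projectively normal, so $\cA\otimes K=\cR\otimes K$. Hence
$A$ also has the Hilbert series \eqref{HilbertEq}. There is a natural map
$A\to R$, which a priori is neither injective nor surjective.

\begin{proposition}\label{ModelProp}
We have $a+s\le\kappa$, and $A=\CC[x,z]/(Q,F)$ for a system
$Q_1,\ldots,Q_{a+s}$, $F_1,\ldots,F_b$ of slice rank greater than $18\kappa$.
In particular, $A$ is a normal domain.
\end{proposition}

\begin{proof}
Write $S:=\CC[x,z]$ and $A=S/I$. The kernel of $K[x,z]\to\cR\otimes K$ is
generated by a regular sequence. It consists of the $a$ quadrics, the $b$
cubics, and $s$ relations that express the $z_i$ as quadrics in $x$. The ideal
$I$ has the same Hilbert function as this kernel, so
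$$
\dim I_2=a+s,\qquad \dim I_3=(N+1)(a+s)+b .
$$
All elements of $I$ vanish in $R$. Comparing dimensions, $I_2$ is the whole
kernel of $S_2\to R_2$. By the choice of the $z_i$ it lies in $\CC[x]$. Let
$Q_1,\ldots,Q_{a+s}$ be a basis of $I_2$. Choose $F_1,\ldots,F_b\in I_3$
linearly independent modulo $S_1I_2$. For degree reasons, the $F_j$ have the
form required in Definition \ref{SystemDef}.

Suppose that an element $\Phi$ of $I_2$ or $I_3$ can be written as
$\Phi=\sum_{i=1}^k\ell_ih_i$, with $k\le19\kappa$ independent linear forms
$\ell_i$ and homogeneous $h_i\in S$. By Proposition \ref{RegularProp}, the
relation $\sum\ell_ih_i=0$ in $R$ is a Koszul relation. So there is a
skew-symmetric matrix $(m_{ij})$ of homogeneous elements of $S$ such that
$h_i':=h_i-\sum_jm_{ij}\ell_j$ vanishes in $R$. Moreover
$\Phi=\sum\ell_ih_i'$. If $\Phi$ has degree two, then $h_i'=0$ and $\Phi=0$. If
$\Phi$ has degree three, then $h_i'\in I_2$ and $\Phi\in S_1I_2$.

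It follows that every nonzero element of $I_2$ has slice rank greater than
$19\kappa$. If $a+s>\kappa$, then $Q_1,\ldots,Q_{\kappa+1}$ is a regular
sequence by Lemma \ref{NormalLem}, which contradicts Lemma \ref{JetLem}. So
$a+s\le\kappa$.

Next, suppose $\sr(\sum\lambda_jG_j)\le18\kappa$. Then $\sum\lambda_jF_j$ lies
in an ideal generated by at most $18\kappa+s\le19\kappa$ linear forms. Hence it
lies in $S_1I_2$, and $\lambda=0$. Thus the system has slice rank greater than
$18\kappa$. It has at most $2\kappa$ members, so by Lemma \ref{NormalLem} it is
a regular sequence and defines a normal domain. This domain has the Hilbert
series \eqref{HilbertEq} and maps onto $A$. So it equals $A$.
\end{proof}

We record that the number $q:=a+s+b$ of equations satisfies
\begin{equation}\label{qEq}
q+b\le2\kappa .
\end{equation}

\section{Thresholds along subvarieties of small codimension}\label{LocalSec}

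We do not know at this point that $\Proj A$ is K-semistable, or even klt.
Nevertheless, its basis products have very mild singularities in small
codimension. Write $\lct_Z$ for the log canonical threshold at the generic
point of $Z$.

\begin{proposition}\label{LocalProp}
Let $Z\subset\Spec A$ be an irreducible homogeneous subvariety of codimension
$p\le b$. Then $\Spec A$ is smooth at the generic point of $Z$, and every basis
product $\sigma\in A$ of level $m\ge1$ satisfies
$$
\lct_Z(\sigma)\ge\Big(\sum_{j<m}M_j\Big)^{-1}=\frac{n+1+o(1)}{mM_m}.
$$
\end{proposition}

\begin{proof}
\noindent{\it Step 1: choice of a point.}
By \eqref{qEq}, $Z$ has codimension at most $2\kappa$ in
$\CC^{N+1}\times\CC^s$. The same bound holds for its projection to $\CC^{N+1}$.
Lemma \ref{NormalLem} shows that $Z\not\subset\Sigma$, which proves the first
statement. Let $(x^0,z^0)$ be a general point of $Z$, and let $B_j$ be the
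quadratic form $\frac12\Hess G_j(x^0)$. By Lemma \ref{HessLem} (ii), applied to
the span of the $Q_i$ and $G_j$, every nontrivial linear combination of the
$Q_i$ and $B_j$ has rank greater than $14\kappa$. Hence
\begin{equation}\label{QBGEq}
\text{the system $(Q_i,B_j,G_j)$ has slice rank greater than $7\kappa$.}
\end{equation}

Choose the coordinate $x_0$ so that, at a general point of $Z$, it does not
vanish and $dx_0$ is not in the span of the $d_xQ_i,d_xF_j$. Set
$$
X:=\Spec A/(x_0-1),\qquad Z_1:=Z\cap X .
$$
Where $x_0\ne0$, the pair $(\Spec A,Z)$ is the product of $(X,Z_1)$ with
$\CC^*$, so we may compute thresholds on $X$. Take a general point
$o=(x^0,z^0)$ of $Z_1$. After a linear change of the remaining coordinates,
$x^0=(1,0,\ldots,0)$. Put $\xi:=(x_1,\ldots,x_N)$ and $\zeta:=z-z^0$, with
weights one and two respectively. We identify $A_m$ with the space of functions
on $X$ given by polynomials in $(\xi,\zeta)$ of weighted degree at most $m$.

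\medskip
\noindent{\it Step 2: hypertangent sections.}
Sorted by weight, the equations of $X$ are
\begin{align*}
h_i(\xi)+Q_i(\xi)&=0,\\
\lambda_j(\xi)+\big[B_j(\xi)+\mu_j(\zeta)\big]
+\Big[G_j(\xi)+\sum_i\ell_{ji}(\xi)\zeta_i\Big]&=0,
\end{align*}
where $h_i,\lambda_j,\mu_j$ are linear. By the choice of $x_0$, the $q$ forms
$h_i,\lambda_j$ are independent. Complete them to a basis by linear forms
$y_1,\ldots,y_{n-s}$ in $\xi$. These are coordinates on the subspace
$T:=\{h=\lambda=0\}\subset\CC^N$, and $(y,\zeta)$ are analytic coordinates on
$X$ at $o$.

For a nonzero germ $f$ at $o$, let $\ini(f)\in P:=\CC[y,\zeta]$ be its part of
lowest weight. The equations show that $h_i$ and $\lambda_j$ have weighted
order at least two on $X$. They also give the following elements and initial
forms:
$$
\begin{array}{lcl}
-h_i\in A_1,&\qquad&Q_i|_T,\\[2pt]
-\lambda_j\in A_1,&&B_j|_T+\mu_j(\zeta),\\[2pt]
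-\lambda_j-B_j(\xi)-\mu_j(\zeta)\in A_2,&&G_j|_T+\sum_i\ell_{ji}|_T\,\zeta_i .
\end{array}
$$
(The forms on the right are nonzero by \eqref{QBGEq}.) List these elements as
$u_1,\ldots,u_{q+b}$ and their initial forms as
$\varphi_1,\ldots,\varphi_{q+b}$. Thus $\varphi_i$ has weight $k_i\in\{2,3\}$,
while $u_i\in A_{k_i-1}$.

\medskip
\noindent{\it Step 3: coordinates adapted to $Z_1$.}
By generic smoothness, near $o$ the map $\zeta:Z_1\to\CC^s$ is a submersion
onto a smooth germ. So $Z_1$ has local equations $\eta_1,\ldots,\eta_p$ of two
kinds. Those of the first kind have independent differentials in $y$. Those of
the second kind are functions of $\zeta$ alone, with independent differentials.
Their initial forms $\bar\eta_i$ are independent linear forms, each in $y$
alone or in $\zeta$ alone. Let $w_i\in\{1,2\}$ be the weight of $\bar\eta_i$.
Complete the $\bar\eta_i$ by a subset $v$ of the variables $y,\zeta$, so that
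$P=\CC[\bar\eta,v]$. Then $(\eta,v)$ are analytic coordinates at $o$ and
$Z_1=\{\eta=0\}$. Initial forms may be computed in these coordinates, with
$\eta_i$ replaced by $\bar\eta_i$.

Modulo $\bar\eta$ and $\zeta$, the $\varphi_i$ become the restrictions of
$Q_i,B_j,G_j$ to a subspace of $\CC^{N+1}$ of codimension at most
$1+q+p\le3\kappa$. By \eqref{QBGEq} and \eqref{qEq}, these restrictions form a
system of slice rank greater than $4\kappa\ge2(q+b)$. By Lemma \ref{NormalLem}
they form a regular sequence. Hence $(\bar\eta,\varphi)$ is a regular sequence
in $P$.

\medskip
\noindent{\it Step 4: leading monomials.}
Let $g$ run over a set of monomials in $v$ that gives a basis of
$P/(\bar\eta,\varphi)$. By Step 3, the products $\varphi^\gamma g$ give a basis
of $P/(\bar\eta)=\CC[v]$. Consider the elements
\begin{equation}\label{BasisEq}
\bar\eta^\alpha u^\gamma g\in A_m,\qquad
w\cdot\alpha+\sum_i(k_i-1)\gamma_i+\deg g\le m .
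\end{equation}
Their initial forms $\bar\eta^\alpha\varphi^\gamma g$ are linearly independent.
The generating function for their number is
$$
\frac1{1-\tau}\cdot\frac{1}{(1-\tau)^{n-s}(1-\tau^2)^s}\cdot
\Big(\frac{1-\tau^2}{1-\tau}\Big)^{a+s+b}\Big(\frac{1-\tau^3}{1-\tau^2}\Big)^b,
$$
which equals \eqref{HilbertEq}. So \eqref{BasisEq} is a basis of $A_m$.

Order the monomials $\eta^\alpha v^\beta$ first by weight, then
lexicographically in $\alpha$, and then lexicographically in $\beta$. The
leading monomial of a germ is the least monomial that occurs in it. The part of
$\bar\eta^\alpha\varphi^\gamma g$ with least exponent of $\bar\eta$ is
$\bar\eta^\alpha\cdot(\varphi^\gamma g\bmod\bar\eta)$, and these parts are still
linearly independent. Therefore the number of leading monomials of $A_m$ with a
given $\alpha$ equals the number of elements of \eqref{BasisEq} with that
$\alpha$. Exactly $M_{m-jw_i}$ of the elements \eqref{BasisEq} have
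$\alpha_i\ge j$ (where $M_l=0$ for $l<0$). It follows that if a basis of $A_m$
has distinct leading monomials, then its product $\sigma'$ has a leading
monomial $\eta^\alpha v^\beta$ with
\begin{equation}\label{ExponentEq}
\alpha_i=\sum_{j\ge1}M_{m-jw_i}\le\sum_{j<m}M_j,\qquad 1\le i\le p .
\end{equation}

\medskip
\noindent{\it Step 5: the threshold.}
Choose positive integer weights on $(\eta,v)$ for which $\eta^\alpha v^\beta$
is the only monomial of $\sigma'$ of least weight. Contracting by these weights
and rescaling, $\sigma'$ converges locally uniformly to $\eta^\alpha v^\beta$.
At the point $\eta=0$, $v=(1,\ldots,1)$, this monomial has threshold
$\min_i1/\alpha_i$. The contractions preserve $\{\eta=0\}$, and $\lct_Z$ is at
least the threshold at any point of $Z_1$. So the semicontinuity theorem of
Demailly--Koll\'ar \cite{DK} gives $\lct_Z(\sigma')\ge\min_i1/\alpha_i$. By
\eqref{ExponentEq}, this is the desired bound for $\sigma'$.

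Finally, let $\sigma$ be any basis product. We may assume that $\lct_Z(\sigma)$
is finite, so it is computed by a divisor $E$ whose center contains $Z$. Any two
filtrations of $A_m$ have a common adapted basis. So there is a basis with
distinct leading monomials that is also adapted to $\mathrm{ord}_E$. Its product
$\sigma'$ satisfies $\mathrm{ord}_E\,\sigma'\ge\mathrm{ord}_E\,\sigma$. Hence
$\lct_Z(\sigma)\ge\lct_Z(\sigma')$.
\end{proof}

\section{Comparing the two limits}\label{CompareSec}

\subsection{An inequality for nested models}

Let $R_K$ be a finitely generated normal graded $K$-domain, with degree zero
part $K$, whose canonical module is freely generated by a homogeneous form
$\Omega$. A \emph{model} of $R_K$ is a finitely generated graded $O$-subalgebra
$\cB\subset R_K$ such that $\cB_0=O$, $\cB\otimes K=R_K$, and $B:=\cB/t\cB$ is
a normal domain. A model is normal, since $t$ is prime and $\cB[1/t]$ is
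normal. On $\Spec\cB$, the divisor of $\Omega\wedge dt$ is a multiple of the
principal divisor $\Spec B$. We define $\Delta(\cB)\in\ZZ$ by
$$
\dv(\Omega\wedge dt)=\Delta(\cB)\cdot\Spec B .
$$

\begin{lemma}\label{CompareLem}
Let $\cB\subset\cB'$ be models, and let $Z$ be the closure of the image of
$\Spec B'\to\Spec B$. Suppose that $\Spec B$ is klt at the generic point of
$Z$, and that $\lct_Z(\sigma)\ge\theta>0$ for every basis product $\sigma\in B$
of level $m$. Then
$$
\Delta(\cB')-\Delta(\cB)\ge\theta\cdot\length(\cB'_m/\cB_m).
$$
\end{lemma}

\begin{proof}
Choose a basis $f_i$ of $\cB_m$ such that the $t^{-l_i}f_i$ form a basis of
$\cB'_m$, and let $f:=\prod f_i$. The length is $\sum l_i$. By inversion of
adjunction \cite{Kaw}, the pair $(\Spec\cB,\Spec B+\theta\dv f)$ is log
canonical at the generic point of $Z$. The morphism $\Spec\cB'\to\Spec\cB$ is
birational. The prime divisor $\Spec B'$ has center $Z$ and discrepancy
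$\Delta(\cB')-\Delta(\cB)$ over $\Spec\cB$. Along this divisor $t$ vanishes to
order one and $f$ to order $\sum l_i$. Its log discrepancy for the pair is
therefore $\Delta(\cB')-\Delta(\cB)-\theta\sum l_i$, and this is nonnegative.
\end{proof}

\subsection{Proof of Theorem \ref{MainThm}}\label{ProofSubSec}

\noindent{\it Step 1: $\cA=\cR$.}
Both $\cA$ and $\cR$ are models of the coordinate ring of the generic fiber. We
take for $\Omega$ the Poincar\'e residue, which has degree $r$. Let $Z$ be the
closure of the image of $\Spec R\to\Spec A$. By Lemma \ref{JetLem} it has
codimension $p\le b$. Set
$$
\Delta:=\Delta(\cR)-\Delta(\cA),\qquad
L_m:=\frac{\length(\cR_m/\cA_m)}{mM_m}.
$$
Proposition \ref{LocalProp} and Lemma \ref{CompareLem} give
\begin{equation}\label{FirstEq}
\Delta\ge(n+1-o(1))L_m .
\end{equation}

For the reverse direction, let $\cA':=\bigoplus_mt^{-lm}\cA_m$. Since $\cR$ is
finitely generated, $\cR\subset\cA'$ for some integer $l>0$. In particular
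$0\le L_m\le l$. The model $\cA'$ is the image of $\cA$ under an automorphism
that multiplies $\Omega$ by $t^{-lr}$. Hence $\Delta(\cA')=\Delta(\cA)+lr$. Now
Lemmas \ref{DeltaLem} and \ref{CompareLem}, applied to $\cR\subset\cA'$, give
$lr-\Delta\ge(r-o(1))(l-L_m)$. That is,
\begin{equation}\label{SecondEq}
\Delta\le rL_m+o(1).
\end{equation}
Since $r<n+1$, \eqref{FirstEq} and \eqref{SecondEq} force $L_m\to0$ and
$\Delta\le0$.

On the other hand, $\Spec\cA$ is regular at the generic point of $Z$, and $Z$
has codimension $p+1$ in it. A divisor with center $Z$ therefore has
discrepancy at least $p$. So $p\le\Delta\le0$. This means that $A\to R$ is
injective. The two rings have the same Hilbert series, so $A=R$, and
$\cA=\cR$ by Nakayama's lemma.

\medskip
\noindent{\it Step 2: $s=0$.}
We now know that $R=\CC[x,z]/(Q,F)$, as in Proposition \ref{ModelProp}. Suppose
$s\ge1$. Choose coordinates so that $x_1,\ldots,x_k$ is a basis of the span of
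the coefficients $\ell_{11},\ldots,\ell_{b1}$ of $z_1$. Here $0\le k\le b$.
Give weight two to $x_1,\ldots,x_k$ and $z_2,\ldots,z_s$. Give weight one to
$z_1$ and to the remaining $x_i$. The lowest weight in each $Q_i$ is then two,
and the lowest weight in each $F_j$ is three. The parts of lowest weight form a
system, whose quadrics and cubic forms are obtained from $Q_i$ and $G_j$ by
setting $x_1=\cdots=x_k=0$. It has slice rank greater than $18\kappa-k>2q$. By
Lemma \ref{NormalLem} it is a regular sequence and defines a normal domain
$B'$.

Consider the constant model $\cB:=R\otimes O$ of $R\otimes K$, with $\Omega$ the
Poincar\'e residue. Let $\cB'\supset\cB$ be generated by the variables, each
divided by $t$ to the power of its weight. Its equations are $t^{-2}Q_i$ and
$t^{-3}F_j$, since these reduce to a regular sequence. So $\cB'$ is a model with
special fiber $B'$. Comparing residues, $\Delta(\cB')-\Delta(\cB)$ is the total
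weight of the variables minus the total weight of the equations:
\begin{equation}\label{DiscEq}
\Delta(\cB')-\Delta(\cB)=(N+1+k)+(2s-1)-2(a+s)-3b=r+k-1 .
\end{equation}

A monomial basis of $B'_m$ is also a basis of $R_m$. So $\length(\cB'_m/\cB_m)$
is the total weight of $B'_m$. To compute it, differentiate the bigraded Hilbert
series of the complete intersection $B'$ with respect to the weight variable.
The result is $(C+o(1))mM_m/(n+1)$. Here $C$ is the sum of the ratios of weight
to degree over the variables, minus the same sum over the equations:
$$
C=(N+1+k)+\big(s-\tfrac12\big)-q=n+1+k-\tfrac12 .
$$
By \eqref{DiscEq} and Lemmas \ref{DeltaLem} and \ref{CompareLem},
$$
r+k-1\ge\frac{rC}{n+1}=r+k-\frac12-\frac{\kappa(k-\frac12)}{n+1}.
$$
This is false, because $\kappa k\le\kappa^2<(n+1)/2$.

Thus $s=0$, and $Y=\Proj R$ is the complete intersection of the quadrics
$Q_1,\ldots,Q_a$ and the cubics $G_1,\ldots,G_b$ in $\PP^N$. \qed

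\section{K-stability versus GIT}\label{GITSec}

We use the K-moduli theorem \cite{LXZ,Xu}. It states that K-semistable Fano
varieties of fixed dimension and volume form an Artin stack of finite type with
a projective good moduli space, and that the closed points of the stack are the
K-polystable varieties. We also use that the general Fano complete
intersection, other than a linear space or a quadric, is K-stable \cite{CDG}.

\begin{proof}[Proof of Theorem \ref{GITThm}]
Theorem \ref{MainThm} shows that (i) implies (ii).

\medskip
\noindent{\it (ii) implies (iii) and the last statement.}
Let $U\subset\Gr$ be the set of $W$ for which $X_W$ is an $n$-dimensional
K-semistable Fano variety. It is open and nonempty. As is standard,
$[U/\PGL(N+1)]$ is an open substack of the K-moduli stack. Indeed, for a
complete intersection $X$ of dimension at least three, $H^1(X,\cO(j))=0$ for
all $j$ and $H^2(X,\cO)=0$, so every small deformation of $X$ comes from
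deforming the equations. Also $\Pic X=\ZZ\cdot\cO(1)$ \cite[XII, 3.7]{SGA2}, so
isomorphisms are linear.

The smooth members are dense in $U$, so by (ii) this substack is also closed.
Hence it has a projective good moduli space $M$, which is a connected component
of the K-moduli space. The morphism $\pi:U\to M$ is a good quotient, and in
particular it is affine. Moreover $\dim M>0$, since the general member is
K-stable and $\dim\Gr>\dim\PGL(N+1)$.

We claim that $\Gr\setminus U$ has codimension at least two. Every invariant
effective divisor on $\Gr$ is the zero set of an invariant section of a power
of the Pl\"ucker bundle, because $\Pic\Gr=\ZZ$ and $\SL(N+1)$ has no
characters. In particular, a nonconstant rational function on $M$ pulls back to
a quotient of invariant sections. So if the claim failed, there would be an
invariant section $f$ of positive degree without zeros on $U$, and an invariant
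section $g$ of positive degree such that $g^{\deg f}/f^{\deg g}$ is not
constant. This function would descend to a regular function on the projective
variety $M$, which is absurd.

Let $L$ be an ample line bundle on $M$. By the claim, $\pi^*L=\cO(k)|_U$ for
some $k$, its $\SL(N+1)$-linearization is the standard one, and
$$
H^0(M,L^j)=H^0(U,\cO(jk))^{\SL(N+1)}=H^0(\Gr,\cO(jk))^{\SL(N+1)} .
$$
As $\dim M>0$, we have $k>0$. So $M=\Gr/\!/\SL(N+1)$. For a nonzero section $f$
as above, with $j>0$, the set $U\cap\{f\ne0\}$ is affine because $\pi$ is
affine. Its complement in the smooth affine variety $\{f\ne0\}$ has codimension
at least two, so this complement is empty. Taking the union over all $f$ shows
that $U$ is the GIT semistable locus. This is (iii). The closed orbits in $U$
are the GIT polystable ones, and they correspond to the K-polystable varieties.
These are exactly the K\"ahler--Einstein ones \cite{Berman,LXZ}.

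\medskip
\noindent{\it (iii) implies (i).}
Let $d\ge4$. Take a nondegenerate quadric $Q$ and a general $c$-dimensional
space $W'$ of forms of degree $d-2\ge2$. Both are GIT semistable, since their
discriminants do not vanish. Let $W:=Q\cdot W'$. For any one-parameter subgroup
of $\SL(N+1)$, the space of initial forms of $W$ is the product of those of $Q$
and $W'$. So the Hilbert--Mumford weights satisfy
$\mu(W)=c\,\mu(Q)+\mu(W')\ge0$, and $W$ is semistable. But $X_W$ strictly
contains the hypersurface $\{Q=0\}$ as a scheme, so it is not a variety.
\end{proof}

\section{Examples}\label{ExamplesSec}

The first example produces singular K\"ahler--Einstein varieties from
combinatorial data. The other two illustrate the two steps of
\S\ref{ProofSubSec} and the role of the degree.

\begin{example}
Let $n\ge920c^2$. Let $E_1,\ldots,E_c$ be disjoint nonempty collections of
triples in $\{0,\ldots,N\}$. Suppose that two triples in the same collection
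share at most one element, and that within each collection all elements lie in
the same number of triples. Set
$$
f_j:=\sum_{\{i,k,l\}\in E_j}x_ix_kx_l,\qquad W:=\mathrm{span}(f_1,\ldots,f_c).
$$
The $f_j$ are orthogonal for the standard unitarily invariant inner product.
For each $j$, the partial derivatives of $f_j$ are orthogonal and have equal
norms. Hence the moment map of $\mathrm{SU}(N+1)$ vanishes at $W$, and $W$ is
polystable by the Kempf--Ness theorem. By Theorem \ref{GITThm}, $X_W$ is an
$n$-dimensional K\"ahler--Einstein Fano variety. It is singular at every
coordinate point. The collections $E_j$ need not have any symmetry.
\end{example}

\begin{example}
Consider the cubics $\ell Q=tG$ in $\PP^{n+1}$, where $\ell,Q,G$ are general
forms of degrees one, two and three. The limit in $\PP^{n+1}$ is reducible.
Adjoining $z=Q/t$ produces the normal limit
$$
\{Q=0,\ \ell z=G\}\subset\PP(1^{n+2},2).
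$$
For large $n$ this is a system as in Proposition \ref{ModelProp}, with
$s=k=1$. So large slice rank alone does not exclude generators of degree two.
This limit is excluded by Step 2 of \S\ref{ProofSubSec}, where the inequality
fails by nearly $1/2$.
\end{example}

\begin{example}
Consider instead the quartics $Q^2=t^2G$. Adjoining $z=Q/t$ produces the double
cover
$$
\{Q=0,\ z^2=G\}\subset\PP(1^{n+2},2)
$$
of a quadric. Here the weight of $z$ cannot be lowered at the cost of a few
linear forms, and the argument of Step 2 does not apply. In dimension three,
such double covers are indeed K-polystable limits of quartics \cite{ACKLP}. The
difference from the previous example is that every factorization of a form of
degree at most three involves a linear factor.
\end{example}

\end{document}
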